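\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{natbib}
\usepackage{hyperref}
\setcitestyle{authoryear,round,citesep={;},aysep={,},yysep={;}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tr}{^{\top}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\cplx}{\mathbb{C}}
\newcommand{\ints}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\delta}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\providecommand{\INPUT}{\item[\textbf{Input:}]}
\providecommand{\OUTPUT}{\item[\textbf{Output:}]}

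\title{A Polynomial-Time Algorithm for Volumes\\ Defined by Few Quadratics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the volume of a bounded set in $\reals^n$ defined by a fixed number of arbitrary quadratic inequalities.
Whether such a set is empty can be decided in polynomial time, but to our knowledge no polynomial-time method was known for estimating its volume, even within a constant factor.
We give a deterministic algorithm that computes the volume to relative error $\eps$ in time polynomial in the input length and in $\log(1/\eps)$, and a sampler with the same running time.
The set need not be convex or connected.
The method also handles Gaussian measure, and the real matrix Bingham--von Mises--Fisher distributions of any fixed rank.
\end{abstract}

\section{Introduction}

Among the simplest non-convex sets in high dimension are those cut from the unit ball by a few quadratic inequalities. We consider the problem of measuring such a set, that is, of computing
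\begin{align} \label{eq:problem}
	\vol \set{x \in \reals^n ~:~ \norm{x} < 1, \quad x\tr A_j x + 2 b_j\tr x + c_j > 0 \quad (j=1,\ldots,k)} ~,
\end{align}
and the related problem of drawing a uniform point from it.
Here $k$ is fixed, $n$ is large, and the symmetric matrices $A_j$ are arbitrary.

Under Gaussian measure, \eqref{eq:problem} becomes the joint distribution function of $k$ quadratic forms, a classical object in statistics \citep{imhof1961,shephard1991}.
In complexity theory it is the counting problem for degree-two threshold functions \citep{de2014,canonne2020}.
With an exponential weight it covers the matrix Bingham distributions of Bayesian low-rank inference \citep{hoff2009} and private principal component analysis \citep{chaudhuri2013}.

The corresponding decision problem is well understood.
For $k=1$ it is the trust region problem, which \cite{hazan2016} solve approximately in linear time.
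For larger $k$ the usual semidefinite relaxation is no longer tight (see \citealt{burer2026} for recent work), but feasibility and optimization remain polynomial \citep{barvinok1993,grigoriev2005,bienstock2016}.
So does the computation of the Betti numbers \citep{basu2009}.

Much less is known about the volume.
Random walks give relative error $\eps$ in time $\poly(n,1/\eps)$ when the set is convex \citep{dyer1991}.
For a single quadratic inequality under Gaussian measure, \cite{canonne2020} obtain relative error and a sampler by diagonalizing the form, which turns it into a sum of independent terms.
This step is not available for two inequalities.
For several inequalities, Monte Carlo and the deterministic algorithm of \cite{de2014} give only additive error, at a cost at least polynomial in its inverse, so they say nothing about exponentially small sets.
The algorithm of \cite{lairez2019} treats general compact semialgebraic sets in time polynomial in the number of digits, but has no polynomial bound in $n$.
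We know of no earlier polynomial-time algorithm, even a randomized one, that approximates \eqref{eq:problem} within a constant factor for $k=2$.

A natural approach is Fourier inversion, since the characteristic function of $k$ quadratic forms is given by a determinant.
This formula has long been used for distribution functions \citep{imhof1961,shephard1991} and for moments \citep{barvinok1993}.
Two obstacles keep it from giving a polynomial-time algorithm.
To detect an exponentially small set one must integrate over exponentially large frequencies, and there the linear and constant terms make the integrand oscillate exponentially often.
In addition, the integrand has exponentially narrow ridges along the curved hypersurface on which the pencil $\sum_j t_j A_j$ is singular.

\paragraph{Our contribution.}
We show that for every fixed $k$, the volume \eqref{eq:problem} can be computed to relative error $\eps$ deterministically, in time polynomial in the input length and in $\log(1/\eps)$.
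We also sample from the set within the same time bound.
The results hold for any number of polynomial conditions on $k$ quadratic functions, which is the generality of the decision algorithm of \cite{grigoriev2005}.
As an application we sample from real matrix Bingham distributions of any fixed rank.
\cite{ge2021} treated rank one and raised the question of higher rank, and \cite{leake2021} treated the complex analog.

Our method resembles in outline the one that \cite{hazan2016} use for the trust region problem.
They absorb the linear term into an extra coordinate and pass to the dual, where the only unknown is the multiplier of a matrix pencil.
They search the dual by bisection, with one eigenvalue computation per step, and then recover a primal point.
Our algorithm has analogous steps for integration in place of optimization, with imaginary multipliers.
Homogenization here has a different role: it makes the dual integrand algebraic, which removes the oscillation.

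The main technical step is to make bisection work near the singular members of the pencil when there are several multipliers.
We bisect one variable at a time and let the endpoints of the intervals move with the nearest complex root.
This yields polynomially many curved cells, on each of which the integrand is almost a polynomial.
The construction uses the projection step of cylindrical algebraic decomposition \citep{collins1975}, and its geometric idea comes from the analytic parametrizations of \cite{yomdin2008} and the complex cells of \cite{binyamini2019}.
We give a self-contained version with the bit complexity that we need.

\section{Setup and Statement of Results} \label{sec:setup}

We work with a more general problem than \eqref{eq:problem}.

\begin{definition}
An instance consists of polynomials $q = (q_1,\ldots,q_k)$ of degree at most two on $\reals^n$, polynomials $p_1,\ldots,p_s$ and $w$ on $\reals^k$, and a Boolean formula $\Phi$ in $s$ variables. All coefficients are rational. The instance defines
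\begin{align*}
	T &= \set{y \in \reals^k ~:~ \Phi\big(p_1(y) > 0, \ldots, p_s(y) > 0\big)} ~, \\
	S &= \set{x \in \reals^n ~:~ \norm{x} < 1,~ q(x) \in T} ~,
	\qquad\quad V = \int_S w(q(x)) \, dx ~.
\end{align*}
\end{definition}

Polynomials are given by the full lists of their coefficients, and $N$ is the bit length of the input. Thus $n$, $s$ and all degrees are at most $N$.
Only $k$ is fixed.
Time is counted in bit operations, and $\poly$ denotes a quantity bounded by a polynomial in $N$ and the precision $L$, where the polynomial may depend on $k$.
A ball of any other rational radius is handled by scaling.

Our main result is the following.

\begin{theorem} \label{thm:main}
Fix $k$. Given an instance and an integer $L \ge 1$, Algorithm~\ref{alg:main} deterministically computes a rational number within $2^{-L}$ of $V$, in time polynomial in $N$ and $L$.
\end{theorem}

The next theorem gives relative error and sampling. Its input includes one more rational polynomial $q_0$ of degree at most two, and $q_0 = 0$ corresponds to the volume and the uniform distribution.

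\begin{theorem} \label{thm:gibbs}
Fix $k$. In time polynomial in $N$ and $L$ one can decide deterministically whether $\vol S = 0$. If $\vol S > 0$, then within the same time bound one can
\begin{enumerate}
\item[(i)] deterministically compute $\ln \int_S e^{q_0(x)} dx$ within $2^{-L}$;
\item[(ii)] draw a point whose law is within total variation distance $2^{-L}$ of the law of $X$ rounded down to the grid $2^{-L}\ints^n$, where $X$ has density proportional to $e^{q_0}$ on $S$.
\end{enumerate}
\end{theorem}

\begin{corollary} \label{cor:gauss}
Fix $k$, and let $X$ be a standard Gaussian vector in $\reals^n$. Then $\Pr(q(X) \in T)$ can be computed within $2^{-L}$ deterministically, in time polynomial in $N$ and $L$.
\end{corollary}

\begin{corollary} \label{cor:stiefel}
Fix $r$. Let $q_0$ be a rational polynomial of degree at most two on $\reals^{n \times r}$, and let $\mu$ be the distribution on $\set{X : X\tr X = I}$ with density proportional to $e^{q_0}$ relative to the invariant probability measure.
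In time polynomial in $L$ and the bit length of $q_0$, one can compute the logarithm of the normalizing constant within $2^{-L}$, and draw a matrix that, under a suitable coupling, is within $2^{-L}$ of a sample from $\mu$ with probability at least $1-2^{-L}$.
\end{corollary}

Both restrictions on the input are needed.
If $k$ is unbounded, the problem contains the volume of a cube cut by a halfspace, which is $\#$P-hard \citep{dyer1988}.
With a single cubic inequality, it is NP-hard to decide whether the volume is positive \citep{nesterov2003}.
Our algorithm is not practical: it uses iterated resultants, so the exponent of its running time grows at least exponentially with $k$.
We leave open whether this exponent can be made $O(k)$, and we do not treat Bingham distributions of growing rank.

In the proofs we normalize the instance as follows.
By rescaling, all coefficients are integers.
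By adding one component to $q$ and one inequality, we have $q_1(x) = \norm{x}^2$ and $p_1(y) = 1-y_1$, and $\Phi$ is false whenever its first argument is false.
Then $S = q^{-1}(T)$.
We fix an integer $\rho = 2^{\poly}$ such that $\norm{q(x)}_\infty \le \rho - 1$ on the unit ball.
The theorems and corollaries are proved in Section~\ref{sub:analysis}.

\section{The Algorithm} \label{sec:algorithm}

Algorithm~\ref{alg:main} summarizes the method. We describe its parts in turn.

\begin{algorithm}[ht] \caption{$\texttt{Volume}\,(q,p,\Phi,w,L)$ \label{alg:main}}
\begin{algorithmic}[1]
\INPUT an instance with $q_j(x) = x\tr A_j x + 2 b_j\tr x + c_j$, and a precision $L$
\OUTPUT a rational number within $2^{-L}$ of $V$ \\[0.2cm]
\STATE choose the parameters $\eta,\sigma,\Lambda,\Theta$ as in Lemma~\ref{lem:dual}
\STATE form the $(n+1)\times(n+1)$ matrices
\begin{align*}
	M_j = \begin{pmatrix} c_j & \sigma b_j\tr \\ \sigma b_j & \sigma^2 A_j \end{pmatrix},
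	\qquad
	E = \begin{pmatrix} 1 & 0 \\ 0 & 0 \end{pmatrix},
	\qquad
	M(y,t) = \sum_{j=1}^k t_j (M_j - y_j E)
\end{align*}
\STATE expand $\Delta(y,t) = \det(I - 2iM(y,t))$ as a polynomial, and likewise the minor $C(y,t)$ obtained by deleting the first row and column of $I-2iM(y,t)$
\STATE approximate the integral $J$ of Eq.~\eqref{eq:dual}, using \texttt{Partition} (Section~\ref{sec:integrator})
\STATE \textbf{return} the real part of the resulting approximation to $\tilde V$
\end{algorithmic}
\end{algorithm}

\paragraph{The dual integral.}
The first step replaces the $n$-dimensional integral by one in $2k$ dimensions, over the values $y$ of the quadratic map and the multipliers $t$.
For real $y$ and $t$, let $\lambda_0,\ldots,\lambda_n$ be the eigenvalues of $M(y,t)$, and set $\Delta^{-1/2} = \prod_l (1-2i\lambda_l)^{-1/2}$ with principal square roots.
This is a continuous function of $(y,t)$, and $|\Delta| \ge 1$.
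Define
\begin{align*}
	F(y,t) &= \Delta(y,t)^{-k} \, \Delta(y,t)^{-1/2} \prod_{j=1}^k \big(1+t_j^2/\Lambda^2\big)^{-1} ~, \\
	T_\eta &= \set{y \in [-\rho,\rho]^k ~:~ \Phi\big(p_1(y) > \eta, \ldots, p_s(y) > \eta\big)} ~.
\end{align*}
The slack $\eta$ lets us treat degenerate instances, such as those where some $p_i \circ q$ vanishes identically, together with all others.
Finally, let
\begin{align} \label{eq:dual}
	J = \int_{T_\eta} \int_{[-\Theta,\Theta]^k} w(y) \, C(y,t)^k \, F(y,t) \, dt \, dy ~,
	\qquad
	\tilde V = \frac{(2k-1)!!}{(2\pi)^k \, c_\sigma} \, J ~,
\end{align}
where $c_\sigma = \Gamma(\frac{n+1}{2}) \, \pi^{-(n+1)/2} \sigma^{-n}$.

\begin{lemma} \label{lem:dual}
In polynomial time one can compute powers of two $\eta < 1$ and $\sigma,\Lambda,\Theta > 1$, each with $\poly$ bits, such that $|V - \tilde V| \le 2^{-L-1}$.
\end{lemma}

\paragraph{Polynomial-time integrator.}
The domain in \eqref{eq:dual} is exponentially large and we need exponential accuracy, so a uniform grid is of no use.
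In Section~\ref{sec:integrator} we show that polynomially many evaluations of $F$ suffice, each of them one eigenvalue computation for the pencil $M(y,t)$.
This gives:

\begin{lemma} \label{lem:integral}
For any $L'$, the integral $J$ can be computed within $2^{-L'}$ in time polynomial in $N$, $L$ and $L'$.
\end{lemma}

\paragraph{Recovering a primal point.}
Additive error turns into relative error because the volume cannot be positive and very small.

\begin{lemma} \label{lem:gap}
There is a polynomial $\beta$, depending only on $k$, such that either $\vol S = 0$ or $\vol S \ge 2^{-\beta(N)}$.
\end{lemma}

We then obtain a random point of $S$ one coordinate at a time, in the manner of \cite{jerrum1986}.
Confining every coordinate to an interval would add $n$ constraints, so we substitute a value for each coordinate as soon as it is drawn.

\begin{lemma} \label{lem:sample}
Suppose that $\vol S > 0$ and $w \circ q \ge 1$ on $S$. Then the conclusion of Theorem~\ref{thm:gibbs}(ii) holds for the density proportional to $w \circ q$ on $S$.
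\end{lemma}

\subsection{Analysis} \label{sub:analysis}

We begin with a bound on the set of points at which an inequality is nearly tight.
Let $\mathcal{N}(\eta)$ be the set of $x \in [-1,1]^n$ such that $|p_i(q(x))| \le 2\eta$ for some $i$ with $p_i \circ q \not\equiv 0$.

\begin{lemma} \label{lem:small}
Given $L'$, one can compute $\eta > 0$ with $\log(1/\eta)$ polynomial in $N$ and $L'$ such that $\vol \mathcal{N}(\eta) \le 2^{-L'}$.
\end{lemma}

\begin{proof}
Let $P \in \ints[x_1,\ldots,x_n]$ be nonzero, of degree at most $D$ in each variable, and let $0 < \del \le 1$.
We claim that $|P| \ge \del^{nD}$ on $[-1,1]^n$ outside a set of volume $2^n nD\del$.
This is clear for $n=0$.
For $n \ge 1$, the leading coefficient of $P$ in $x_n$ has modulus at least $\del^{(n-1)D}$ outside a set of volume $2^n(n-1)D\del$, by induction.
Fix $x_1,\ldots,x_{n-1}$ for which this bound holds.
Outside a set of length $2D\del$, the variable $x_n$ is at distance at least $\del$ from every complex root, and the claim follows by factoring $P$.

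Now apply the claim to each nonzero $p_i \circ q$, with $D = 2\max_i \deg p_i$, $\del = 2^{-L'-n}/(snD)$ and $2\eta < \del^{nD}$.
\end{proof}

Next, we derive the dual integral.

\begin{proof}[Proof of Lemma~\ref{lem:dual}]
Let $g = (\alpha,z)$ be a standard Gaussian vector in $\reals \times \reals^n$, and let $x = \sigma z/\alpha$.
Then $x$ has the Cauchy density $c_\sigma (1+\norm{x}^2/\sigma^2)^{-(n+1)/2}$, and
\begin{align} \label{eq:homog}
	g\tr (M_j - y_j E) \, g = \alpha^2 \, (q_j(x) - y_j) ~.
\end{align}
Let $\zeta \in \reals^k$ be independent of $g$, with independent coordinates of density $\frac12 e^{-|u|}$, and put
\[
	Y = q(x) + \frac{\zeta}{\Lambda \alpha^2} ~, \qquad f = w \cdot \one_{T_\eta} ~, \qquad f_0 = (w \circ q) \cdot \one_S ~.
\]
We compare $\E f(Y)/c_\sigma$ first with $V$ and then with $\tilde V$.

\paragraph{The primal side.}
Let $G = 2^{\poly}$, $G \ge 1$, bound $|w|$ and the Lipschitz constants of $w$ and all $p_i$ on $[-\rho,\rho]^k$, in the maximum norm.
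Let $\tau = \eta/G$, and suppose that $\norm{Y - q(x)}_\infty < \tau$.
If $\norm{x} \ge 1$, then $p_1(Y) < \eta$, so $f(Y) = f_0(x) = 0$.
If $\norm{x} < 1$, then $Y \in [-\rho,\rho]^k$ and $|p_i(Y) - p_i(q(x))| < \eta$ for all $i$.
If moreover $x \notin \mathcal{N}(\eta)$, then each $p_i(q(x))$ is either at most $0$ or larger than $2\eta$.
In that case $p_i(Y) > \eta$ exactly when $p_i(q(x)) > 0$, and so $|f(Y) - f_0(x)| \le \eta$.
The density of $x$ is at most $c_\sigma$, and therefore
\begin{align*}
	\E\,|f(Y) - f_0(x)| \le c_\sigma \big( 2^n \eta + 2G \vol \mathcal{N}(\eta) \big) + 2G \Pr\big( \norm{Y-q(x)}_\infty \ge \tau \big) ~.
\end{align*}
The last event requires $\alpha^2 \le (\Lambda\tau)^{-1/2}$ or $\norm{\zeta}_\infty \ge (\Lambda\tau)^{1/2}$.
Also, on the unit ball the density of $x$ is at least $c_\sigma(1 - n/\sigma^2)$.
Hence
\begin{align} \label{eq:primal-err}
	\left| \frac{\E f(Y)}{c_\sigma} - V \right|
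	\le 2^n \eta + 2G \vol \mathcal{N}(\eta) + \frac{2^n G n}{\sigma^2}
	+ \frac{2G}{c_\sigma} \Big( (\Lambda\tau)^{-1/4} + k e^{-\sqrt{\Lambda\tau}} \Big) ~.
\end{align}

\paragraph{The dual side.}
Consider the kernel
\[
	\kappa(u) = \frac{\Lambda}{2} e^{-\Lambda|u|} = \frac{1}{2\pi} \int_{\reals} \frac{e^{itu}}{1+t^2/\Lambda^2} \, dt ~.
\]
Given $g$, the density of $Y$ at $y$ is $\prod_j \alpha^2 \kappa(\alpha^2(q_j(x)-y_j))$.
By \eqref{eq:homog} and Fubini's theorem, $Y$ has the density
\[
	h(y) = \frac{1}{(2\pi)^k} \int_{\reals^k} \E\Big[ \alpha^{2k} e^{\,i g\tr M(y,t) g} \Big] \prod_{j=1}^k \big(1+t_j^2/\Lambda^2\big)^{-1} dt ~.
\]
The first diagonal entry of $(I-2iM)^{-1}$ is $C/\Delta$, so the Gaussian integral formula gives
$\E \exp(a\alpha + i g\tr M g) = \Delta^{-1/2} \exp(a^2 C/(2\Delta))$ for all real $a$.
Comparing the coefficients of $a^{2k}$, we get
\[
	\E\big[ \alpha^{2k} e^{\,i g\tr M g} \big] = (2k-1)!! \; C^k \Delta^{-k} \Delta^{-1/2} ~.
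\]
Thus $\E f(Y)/c_\sigma = c_\sigma^{-1} \int f h$ is the expression for $\tilde V$ with $\Theta = \infty$.
The last expectation has modulus at most $\E\alpha^{2k} = (2k-1)!!$, so truncating the integral costs
\begin{align} \label{eq:dual-err}
	\left| \frac{\E f(Y)}{c_\sigma} - \tilde V \right|
	\le \frac{(2k-1)!!}{(2\pi)^k c_\sigma} \cdot G (2\rho)^k \cdot k (\pi\Lambda)^{k-1} \cdot \frac{2\Lambda^2}{\Theta} ~.
\end{align}
Choose $\eta$ by Lemma~\ref{lem:small}, then $\sigma$, then $\Lambda$, and then $\Theta$.
With $\poly$ bits each, they make all five terms on the right of \eqref{eq:primal-err} and \eqref{eq:dual-err} at most $2^{-L-4}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:integral}]
We check the hypotheses of Theorem~\ref{thm:integrate} below, with $m = 2k$, after scaling $[-\rho,\rho]^k \times [-\Theta,\Theta]^k$ to the cube.
The polynomials $\Delta$ and $C$ have $2k$ variables and degree at most $2(n+1)$, so they can be found by interpolation in polynomial time.
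Take $U = wC^k$ and $Q = \Delta^{2k+1} \prod_j (1+t_j^2/\Lambda^2)^2$.
At real points we have $|Q| \ge 1$ and $F^2 Q = 1$.
To evaluate $F$ at a rational point, compute the eigenvalues of $M(y,t)$ to the required precision.
This suffices because $\lambda \mapsto (1-2i\lambda)^{-1/2}$ is bounded by one and $1$-Lipschitz on $\reals$.
\end{proof}

The main theorem follows.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The factor multiplying $J$ in \eqref{eq:dual} is at most $2^{\poly}$ and can be computed to any precision in polynomial time. Also $|J| \le 2^{\poly}$.
So Lemma~\ref{lem:integral} with $L' = \poly$ gives $\tilde V$ within $2^{-L-1}$ in polynomial time.
By Lemma~\ref{lem:dual}, the output is within $2^{-L}$ of $V$.
\end{proof}

For Lemma~\ref{lem:gap} we use Theorem~1.2 of \cite{grigoriev2005}, which states the following.
Let $\tilde q : \reals^{n} \to \reals^{k}$ be a quadratic map and $\tilde p$ a polynomial of degree $d$ on $\reals^k$, both with integer coefficients of bit length at most $B$.
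Then every connected component of $\set{\tilde p \circ \tilde q = 0}$ contains a point with a real univariate representation of degree $(dn)^{O(k)}$ and bit length $B(dn)^{O(k)}$.
In particular, the coordinates of this point are at most $2^{B(dn)^{O(k)}}$ in modulus.

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Let $P$ be the product of those $p_i$ for which $p_i \circ q \not\equiv 0$, and let $\Omega = \set{x : P(q(x)) \ne 0}$.
The complement of $\Omega$ is a null set, and each $p_i \circ q$ has constant sign on each component of $\Omega$.
So if $\vol S > 0$, then $S$ contains a component $\Omega_1$.

The set $\set{(x,u) : u\,P(q(x)) - 1 = 0}$ projects homeomorphically onto $\Omega$, and it has the form above for the quadratic map $(x,u) \mapsto (q(x),u)$.
Hence $\Omega_1$ contains a point $x$ with $|P(q(x))| \ge 2^{-\poly}$.
This point lies in the unit ball, and $P \circ q$ is $2^{\poly}$-Lipschitz on the ball of radius two.
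So a ball of radius $2^{-\poly}$ around $x$ lies in $\Omega$, and therefore in $\Omega_1$.
Its volume is at least $2^{-\poly}$, and none of these bounds involves $L$.
\end{proof}

By Theorem~\ref{thm:main} and Lemma~\ref{lem:gap}, we can decide in polynomial time whether $\vol S = 0$.
When $w \circ q \ge 1$ on $S$ we have $V \ge \vol S$, so we can also compute $V$ to relative error $2^{-L}$.

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Let $\eps = 2^{-L}/(3n)$ and $f_0 = (w \circ q) \one_S$.
For an integer $b \ge L$, let $r_j$ be the map on $[-1,1)^n$ that rounds the first $j$ coordinates down to multiples of $2^{-b}$.
Let $\mu_j$ be the distribution on $[-1,1)^n$ with density proportional to $f_0 \circ r_j$, so that $\mu_0$ is the target.

Let $G' = 2^{\poly}$ bound $|w \circ q|$ and the Lipschitz constants of $w \circ q$ and all $p_i \circ q$ on the cube, in the maximum norm.
If $G' 2^{-b} \le \eta$ and $x \notin \mathcal{N}(\eta)$, then $x$ and $r_j(x)$ satisfy the same inequalities. Hence
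\[
	\norm{f_0 \circ r_j - f_0}_{L^1} \le 2^n \eta + 2G' \vol \mathcal{N}(\eta) ~.
\]
By Lemmas~\ref{lem:gap} and~\ref{lem:small}, suitable $\eta$ and $b = \poly$ make this at most $\eps V$.
Then every $\mu_j$ is within total variation distance $\eps$ of $\mu_0$.

The sampler draws grid values $a_1,\ldots,a_n$ in order.
Given $a = (a_1,\ldots,a_{j-1})$, it draws $a_j$ as the rounded value of $x_j$, where $(x_j,\ldots,x_n)$ has density proportional to $f_0(a,\cdot)$.
It does so by halving the range $[-1,1)$ of $x_j$ a total of $b+1$ times, each time choosing a half with probability proportional to its mass.
If both masses vanish it chooses arbitrarily.
Each mass is the value of an instance of polynomial length, with quadratic map $(q(a,\cdot),x_j)$ and two more inequalities.
We compute the masses to small relative error, so that step $j$ is carried out within total variation distance $\eps$, in polynomial time.

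Without this error, step $j$ draws exactly from the conditional law, under $\mu_{j-1}$, of the $j$th rounded coordinate given the previous ones.
Let $d_j$ be the distance between the law of $(a_1,\ldots,a_j)$ and the law of the first $j$ rounded coordinates under $\mu_0$.
Passing from $\mu_0$ to $\mu_{j-1}$, taking step $j$, and passing back gives $d_j \le d_{j-1} + 3\eps$.
So $d_n \le 2^{-L}$, and we finish by rounding down to the grid $2^{-L}\ints^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
We have seen how to decide whether $\vol S = 0$, so assume that it is positive.
Add $q_0$ to the quadratic map.
By binary search, find an integer $c$ such that $S \cap \set{q_0 > c}$ has positive volume and $S \cap \set{q_0 > c+1}$ does not.
By Lemma~\ref{lem:gap}, $\int_S e^{q_0 - c} \ge 2^{-B}$ for a known $B = \poly$.

Let $H = B + n + L + 10$ and $S' = S \cap \set{c - H < q_0 \le c+1}$.
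The set $S \setminus S'$ contributes at most $2^n e^{-H}$ to this integral, which is at most a $2^{-L-10}$ fraction of it.
On $S'$, the quantity $u = q_0 - c + H$ lies in $(0,H+1]$.
In that range the Taylor polynomial of $e^u$ of degree $6(H+1)$ is at least one and has relative error at most $2^{-H}$.
Take this polynomial as the weight $w$ on $S'$.
Part (i) now follows by computing $V$ to relative error $2^{-L-3}$ and adding $c-H$ to its logarithm.
Part (ii) follows from Lemma~\ref{lem:sample} with precision $L+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
Let $R = \lceil 2\sqrt{n+L+2} \, \rceil$. Then $\Pr(\norm{X} \ge R) \le 2^{n/2} e^{-R^2/4} \le 2^{-L-2}$.
Apply Theorem~\ref{thm:gibbs}(i) in the variable $x = X/R$ with $q_0(x) = -R^2\norm{x}^2/2$, and multiply the integral by $R^n (2\pi)^{-n/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stiefel}]
For $0 < \del < 1/2$, let $S = \set{X : \norm{X\tr X - I}_F < \del}$.
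This set has positive volume, lies in the ball of radius $2r$, and is given by one polynomial inequality in $r(r+1)/2$ quadratic functions.
For $X \in S$, the polar factor $O(X) = X (X\tr X)^{-1/2}$ satisfies $\norm{X - O(X)}_F < \del$.
Hence $|q_0(X) - q_0(O(X))| \le G\del$, where $G = 2^{\poly}$ is a Lipschitz constant of $q_0$ on that ball.

Since $S$ is invariant under left multiplication by orthogonal matrices, $O(X)$ has the invariant distribution when $X$ is uniform on $S$.
So $\int_S e^{q_0} / \vol S$ is within a factor $e^{G\del}$ of the normalizing constant.
Likewise, when $X$ has density proportional to $e^{q_0}$ on $S$, the density of $O(X)$ is within a factor $e^{2G\del}$ of that of $\mu$.
Take $\del = 2^{-L-4}/G$, with $G \ge 1$, and apply Theorem~\ref{thm:gibbs} with precision $L + O(\log(nr))$.
\end{proof}

\section{Integrating the Dual in Polynomial Time} \label{sec:integrator}

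In this section the dimension $m$ is fixed. We approximate integrals of the form
\begin{align} \label{eq:integral}
	\int_{W} U(u) \, F(u) \, du ~, \qquad F^2 Q = 1 ~,
\end{align}
where $U$ and $Q$ are polynomials with coefficients in $\mathbb{Q}[i]$, $|Q| \ge 1$ on $[-1,1]^m$, and $F$ is continuous on $[-1,1]^m$.
The set $W \subseteq [-1,1]^m$ is given by a Boolean formula in strict inequalities between rational polynomials.
Here $\poly$ refers to the length of these data and to $L$.
We use the standard facts that resultants and square-free parts in a fixed number of variables can be computed in polynomial time \citep{basu2006}, as can the complex roots of a univariate polynomial to any given number of bits \citep{pan2002}.

Let $\D_\theta$ denote the closed complex polydisc of radius $\theta$ around the origin.
A \emph{chart} is a map $\psi : \cplx^m \to \cplx^m$ of the form
\[
	\psi_j(v) = a_j(v_1,\ldots,v_{j-1}) + v_j \, b_j(v_1,\ldots,v_{j-1}) \qquad (j=1,\ldots,m) ~,
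\]
where $a_j,b_j$ are rational polynomials and $b_j > 0$ on $[-1,1]^{j-1}$.
Its \emph{cell} is $\psi([-1,1]^m)$.
A chart is injective on the real cube and has Jacobian $\prod_j b_j$, so polynomials can be integrated over a cell exactly.
Algorithm~\ref{alg:partition} covers almost all of the cube by cells that stay away from the complex zeros of a given polynomial.

\begin{algorithm}[ht] \caption{$\texttt{Partition}\,(P,L)$ \label{alg:partition}}
\begin{algorithmic}[1]
\INPUT a nonzero $P \in \ints[u,y]$, where $(u,y) \in \cplx^{m-1} \times \cplx$, and a precision $L$
\OUTPUT charts satisfying Lemma~\ref{lem:partition} (for $m=0$, the single trivial chart) \\[0.2cm]
\STATE replace $P$ by the square-free part of $(y^2-1)P$, and let $R = \Res_y(P,\partial_y P)$
\STATE invoke $\texttt{Partition}(R,L+2)$, and subdivide its charts so that \eqref{eq:rigid} holds
\FOR {each resulting chart $\chi$}
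	\STATE bisect $[-1,1]$, accepting the intervals that are far from all roots of $P(\chi(0),\cdot)$
	\STATE replace each endpoint $a$ by a polynomial $e_a(v)$ that follows a nearest root
	\STATE for each accepted interval, with moving endpoints $e_-$ and $e_+$, output
	\begin{align} \label{eq:chart}
		\psi(v,v_m) = \Big( \chi(v), ~ \frac{e_+(v) + e_-(v)}{2} + v_m \, \frac{e_+(v) - e_-(v)}{2} \Big)
	\end{align}
\ENDFOR
\end{algorithmic}
\end{algorithm}

The result of this section is the following.

\begin{theorem} \label{thm:integrate}
Fix $m$, and suppose that $F$ can be evaluated at rational points in time polynomial in the input length, the length of the point and the number of bits required.
Then \eqref{eq:integral} can be computed within $2^{-L}$ in polynomial time.
\end{theorem}

The proof uses two lemmas. The first says that a polynomial varies slowly away from its complex zeros.

\begin{lemma} \label{lem:zerofree}
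Let $g$ be a polynomial of total degree at most $D$ with no zero in $v_0 + \D_\theta$. If $\norm{v-v_0}_\infty \le \gamma\theta$ with $\gamma < 1$, then
\[
	|g(v)/g(v_0)| \ge (1-\gamma)^D \qquad \text{and} \qquad |g(v)/g(v_0) - 1| \le (1+\gamma)^D - 1 ~.
\]
\end{lemma}

\begin{proof}
As a polynomial in $\zeta$, the ratio $g(v_0 + \zeta(v-v_0))/g(v_0)$ is a product of at most $D$ factors $1 - \omega\zeta$, each with $|\omega| \le \gamma$. Set $\zeta = 1$.
\end{proof}

\begin{lemma} \label{lem:partition}
For fixed $m$, \texttt{Partition} runs in polynomial time, and its charts $\psi$ have the following properties:
\begin{enumerate}
\item[(a)] the cells lie in $[-1,1]^m$, overlap only in null sets, and leave at most $2^{-L}$ of the volume of the cube uncovered;
\item[(b)] $P \circ \psi$ has no zero in $\D_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial.
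Line~1 only enlarges the zero set of $P$.
After it, let $d$ be the degree of $P$ in $y$ and $\ell(u)$ the leading coefficient.
The polynomial $R$ is nonzero because $P$ is square-free, and it is divisible by $\ell$.

\paragraph{Subdividing the base.}
Let $\chi$ be a chart returned by the recursive call.
Since $R \circ \chi$ has no zero in $\D_2$, the polynomial $P(\chi(v),\cdot)$ has $d$ distinct roots for every $v \in \D_2$.
The polydisc is simply connected, so they are given by holomorphic functions $\xi_1(v),\ldots,\xi_d(v)$ on its interior.
Two of them are the constants $\pm 1$.

The values of $R \circ \chi$ and $\ell \circ \chi$ at the origin are nonzero rationals with $\poly$ bits.
By Lemma~\ref{lem:zerofree}, both functions have modulus at least $2^{-\poly}$ on $\D_{3/2}$.
Cauchy's root bound then gives $|\xi_j| \le 2^{\poly}$ there.
Using the identity $R = \pm \ell^{2d-1} \prod_{j<l} (\xi_j - \xi_l)^2$, we can therefore compute a positive integer $B = \poly$ such that on $\D_{3/2}$,
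\begin{align} \label{eq:rootbounds}
	|\xi_j| \le 2^B \qquad \text{and} \qquad 2^{-B} \le |\xi_j - \xi_l| \le 2^B \quad (j \ne l) ~.
\end{align}

Let $K = 2^{14} B$, and split $[-1,1]^{m-1}$ into $K^{m-1}$ equal cubes.
Let $v_0$ be the center of one of them, and let $v \in \D_4$. For $j \ne l$ the function
\[
	h(\zeta) = \log \frac{(\xi_j - \xi_l)(v_0 + \zeta v/8)}{(\xi_j - \xi_l)(v_0)} ~, \qquad h(0) = 0 ~,
\]
is holomorphic on the unit disc and has real part at most $2B$.
The Borel--Carath\'eodory inequality gives $|h(\zeta)| \le 4B|\zeta|/(1-|\zeta|)$.
Hence $|h(8/K)| \le 2^{-8}$ and $|e^{h(8/K)} - 1| \le 1/100$.

We replace $\chi$ by the $K^{m-1}$ charts $v \mapsto \chi(v_0 + v/K)$.
From now on $\chi$ is one of these, and the $\xi_j$ are functions of the new variable.
They satisfy \eqref{eq:rootbounds} on $\D_4$.
Write $z_j = \xi_j(0)$ and $\phi_j = \xi_j - z_j$. We have shown that
\begin{align} \label{eq:rigid}
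	|\phi_j(v) - \phi_l(v)| \le \tfrac{1}{100} \, |z_j - z_l| \qquad \text{for all } v \in \D_4 \text{ and all } j,l ~.
\end{align}
So two roots that are close together move almost in parallel.

Define the index $\bar\jmath$ by $z_{\bar\jmath} = \overline{z_j}$.
As $P$ and $\chi$ have real coefficients, $v \mapsto \overline{\xi_j(\bar v)}$ is again a root function, and so it equals $\xi_{\bar\jmath}$.
Thus $\nu_j = (\phi_j + \phi_{\bar\jmath})/2$ is holomorphic and has real Taylor coefficients.

\paragraph{Bisection.}
Let $\del$ be the largest power of two with $2^{m-1} \cdot 20 d \del \le 2^{-L-1}$.
For real $c$, let $\varrho(c) = \min_j |c - z_j|$.
Starting from $[-1,1]$, we treat an interval with center $c$ and half-length $r$ as follows.
Estimate $\varrho(c)$ within $\del$, and accept the interval if the estimate is at least $6r$.
Otherwise reject it, and bisect it if $r > \del$ or discard it if $r = \del$.

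Accepted intervals have $\varrho(c) \ge 5r$, and rejected ones have $\varrho(c) \le 7r$.
So at most $8d$ intervals of each length are rejected.
The first interval is rejected, because $\pm 1$ are roots.
Hence every final interval, accepted or discarded, has a rejected parent, and so satisfies $\varrho(c) \le 15r$.

\paragraph{Moving the endpoints.}
For each endpoint $a$ of a final interval, choose an index $j(a)$ with $|a - z_{j(a)}| \le \varrho(a) + \del$, and let
\[
	e_a(v) = a + \tilde\nu_{j(a)}(v) ~,
\]
where $\tilde\nu_j$ is a rational polynomial within $\del/100$ of $\nu_j$ on $\D_2$, supplied by Lemma~\ref{lem:taylor} below.
For $a = \pm 1$ we choose the constant root and take $e_a = a$.

Consider a final interval with endpoints $c \pm r$, indices $j_\pm$ and moving endpoints $e_\pm$.
The points $z_{j_\pm}$ are within $r + 16r + \del \le 20r$ of $c$.
The same holds for their conjugates, since $c$ is real.
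So \eqref{eq:rigid} gives, on $\D_2$ and for every $l$,
\begin{align}
	|e_+ - e_- - 2r| &\le \tfrac{1}{100}(40r + 2\del) < r/2 ~, \label{eq:length} \\
	|\tilde\nu_{j_\pm} - \phi_l| &\le \tfrac{1}{100} \big( 21r + |c - z_l| \big) ~. \label{eq:follow}
\end{align}

\paragraph{Correctness.}
By \eqref{eq:length}, for real $v \in [-1,1]^{m-1}$ the moving endpoints keep their order.
The first and last are $-1$ and $1$, so the moved intervals tile $[-1,1]$, and \eqref{eq:chart} is a chart.
The discarded intervals have total length at most $8d \cdot \frac52 \del = 20d\del$ in each fiber.
They account for a volume of at most $2^{-L-1}$.
The part of the base missed by the recursive call accounts for at most $2 \cdot 2^{-L-2}$. This proves (a).

For an accepted interval and $(v,v_m) \in \D_2$, we have
\[
	\psi_m - \xi_l = (c - z_l) + \Big( \frac{\tilde\nu_{j_+} + \tilde\nu_{j_-}}{2} - \phi_l \Big) + v_m \, \frac{e_+ - e_-}{2} ~.
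\]
By \eqref{eq:length}, \eqref{eq:follow} and $|c - z_l| \ge 5r$, the modulus of this is at least $(0.99 \cdot 5 - 0.21 - 2.5)\,r > 0$.
Hence $P \circ \psi = (\ell \circ \chi) \prod_l (\psi_m - \xi_l)$ has no zero in $\D_2$, which proves (b).

\paragraph{Running time.}
There is one recursive call, on an input of polynomial length.
Each chart that it returns gives rise to $O(K^{m-1} d \log(1/\del))$ charts, each computed in polynomial time.
The depth of the recursion is the constant $m$, so the total time is polynomial.
\end{proof}

We are now ready to compute the integral.

\begin{proof}[Proof of Theorem~\ref{thm:integrate}]
Let $\bar Q$ be $Q$ with conjugated coefficients.
Let $P$ be the product of $Q\bar Q$ and the nonzero polynomials that define $W$, scaled to have integer coefficients.
Let $G = 2^{\poly}$, $G \ge 1$, bound $|U|$ on the cube.
Run \texttt{Partition} on $P$ so that the uncovered volume is at most $2^{-L-1}/G$.
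Since $|F| \le 1$, the uncovered set contributes at most $2^{-L-1}$ to \eqref{eq:integral}.

Each cell is connected and contains no zero of $P$, so it lies inside $W$ or outside it.
We find out which by testing $\psi(0)$.
For a cell inside $W$, let $g = Q \circ \psi$ and let $D \ge 1$ bound its total degree.
Split $[-1,1]^m$ into $(4D)^m$ equal cubes, and consider one of them, with center $v_0$.
The polynomial $g$ has no zero in $v_0 + \D_1$.
By Lemma~\ref{lem:zerofree}, the polynomial $h = g/g(v_0) - 1$ satisfies $|h| \le e^{1/4} - 1 < 1/2$ on this cube.
There we have
\[
	F(\psi(v)) = F(\psi(v_0)) \, (1+h(v))^{-1/2} ~,
\]
because both sides are continuous and nonzero, have the same square, and agree at $v_0$.

Replace $(1+h)^{-1/2}$ by the first $H$ terms of its binomial series, and $F(\psi(v_0))$ by an approximation within $2^{-H}$.
This changes $F \circ \psi$ by at most $2^{2-H}$.
After multiplication by $U \circ \psi$ and the Jacobian, the integrand is a polynomial of polynomial length, which we integrate exactly.
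The total error over all cells is at most $2^m G \, 2^{2-H}$, and this is at most $2^{-L-1}$ for some $H = \poly$.
\end{proof}

\subsection{Approximating the Root Functions} \label{sub:roots}

It remains to construct the polynomials $\tilde\nu_j$. We keep the notation of the proof of Lemma~\ref{lem:partition}.

\begin{lemma} \label{lem:taylor}
Suppose that the root functions are holomorphic and satisfy \eqref{eq:rootbounds} on $\D_4$.
Then a rational polynomial within $\del/100$ of $\nu_j$ on $\D_2$ can be computed in time polynomial in $B$, $\log(1/\del)$ and the lengths of $P$ and $\chi$.
\end{lemma}

\begin{proof}
For $m=1$ we have $\nu_j = 0$, so let $m \ge 2$.
Write $\phi_j(v) = \sum_\kappa c_\kappa v^\kappa$. The Taylor coefficients of $\nu_j$ are the real parts of the $c_\kappa$.
Since $|\phi_j| \le 2^{B+1}$ on $\D_4$, Cauchy's estimates give $|c_\kappa| \le 2^{B+1} 4^{-|\kappa|}$.
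So dropping all terms in which some exponent is at least $H$ changes $\nu_j$ on $\D_2$ by at most $m 2^{B+m-H}$.
We take $H = O(B + \log(1/\del))$ to make this at most $\del/200$.
It remains to compute $H^{m-1}$ coefficients to polynomially many bits.

Let $0 < \theta \le 2^{-2B-3}$. By the Schwarz lemma, $|\phi_j| \le 2^{-B-4}$ on $\D_\theta$.
For $v \in \D_\theta$, therefore, $\xi_j(v)$ is the only root of $P(\chi(v),\cdot)$ within $2^{-B-1}$ of $z_j$, and we can evaluate it by univariate root finding.
Averaging over all $(m-1)$-tuples $\omega$ of $H$th roots of unity gives, for each remaining $\kappa$,
\[
	\frac{1}{H^{m-1}} \sum_\omega \phi_j(\theta\omega) \, (\theta\omega)^{-\kappa}
	= \sum_{\lambda \in \ints_{\ge 0}^{m-1}} c_{\kappa + H\lambda} \, \theta^{H|\lambda|}
	= c_\kappa + O(2^B \theta^H) ~.
\]
A value of $\theta$ with polynomially many bits makes the last term as small as required.
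We have $|(\theta\omega)^{-\kappa}| \le \theta^{-mH}$, and $\phi_j$ is $O(2^B)$-Lipschitz on $\D_1$.
So it suffices to approximate the nodes, and the values of $\phi_j$ at them, to polynomially many bits.
\end{proof}

\end{document}
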